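\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainL}{Main Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\MD}{\mathcal{D}}
\newcommand{\MN}{\mathcal{N}}
\newcommand{\MT}{\mathcal{T}}
\newcommand{\MX}{\mathcal{X}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tw}{\operatorname{tw}}

\begin{document}

\title[Premodels for several cycles of Siegel disks]{Round circle premodels for rational maps with several cycles of Siegel disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

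\begin{abstract}
Thurston's theorem decides which postcritically finite branched coverings of the sphere are equivalent to rational maps. Zhang extended it to coverings with one fixed rotation disk of bounded type, but the same criterion is false for two disks.

We solve the realization problem for coverings of any degree with any number of cycles of bounded type rotation disks, when each cycle carries one simple critical point and the other critical orbits are finite. Besides Thurston obstructions there is exactly one further obstruction, and it matters only if two cycles have the same period and opposite rotation numbers. As an application, we determine which pairs of quadratic polynomials with bounded type Siegel disks of \textit{arbitrary periods} are conformally mateable. Yampolsky and Zakeri had answered this for period one. The proof adapts the round circle premodel of Yang, Zhang and Zhang to several circles.
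\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

A \textit{Siegel disk} of a rational map is a periodic Fatou component on which the first return map is conformally conjugate to an irrational rotation $z\mapsto e^{2\pi i\theta}z$ of the unit disk. Suppose that $\theta$ is of \textit{bounded type}, so that its continued fraction has bounded entries. Then the disks in the cycle are bounded by quasi-circles, one of which passes through a critical point. This was proved for all rational maps by Zhang \cite{Zha11}, after work of Douady, Herman, Zakeri and Shishikura on polynomials. Such maps therefore have topological models, and one may ask which models come from rational maps.

For postcritically finite coverings the answer is Thurston's theorem \cite{DH93}, and attracting cycles were added in \cite{CT11} and \cite{ZJ09}. Zhang \cite{Zha08} showed that Thurston's criterion remains valid in the presence of a single fixed rotation disk of bounded type. His method passes to a Blaschke product by reflecting in the boundary of that disk.

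With two disks the criterion fails. As Wang \cite{Wan14} points out, the formal mating of two Siegel polynomials with opposite rotation numbers has no Thurston obstruction and no rational realization. More recently, Dudko and Luo \cite{DL25} studied Siegel maps with many cycles on the boundaries of hyperbolic components, and proved that Sierpi\'nski carpet components of disjoint type are bounded. We know of no general realization criterion for several disks.

The best known case of the problem is mating. Douady and Hubbard proposed to describe quadratic rational maps by gluing two filled Julia sets along their boundaries. For postcritically finite quadratic polynomials this is possible exactly when the parameters are not in conjugate limbs of the Mandelbrot set (\cite{Ree92}, \cite{Tan92}, \cite{Shi00}). For Siegel polynomials the basic result is the following.

\begin{thm}[\cite{YZ01}]\label{thm:YZ}
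Two quadratic polynomials with fixed Siegel disks of bounded type rotation numbers $\theta$ and $\nu$ are conformally mateable if and only if $\theta+\nu\notin\Z$.
\end{thm}

Such a polynomial has since been mated with the basilica \cite{Yan15}, with polynomials having a parabolic fixed point \cite{FY23}, and with postcritically finite polynomials \cite{FZ24}. In all these papers the Siegel disk is fixed. For higher periods, Epstein's compactness theorem \cite{Eps00} supplies rational maps with the right multipliers, but it does not describe their dynamics.

\subsection{Main results}

A \textit{simple Siegel map} is an orientation-preserving branched covering $F$ of $S^2$ of degree $d\ge2$, together with a non-empty finite family of disjoint closed Jordan domains $D_p$, $p\in A$. Each $D_p$ has an orientation-preserving chart onto $\overline\D$. We write $\MD=\bigcup_{p\in A}D_p$ and require that:
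\begin{enumerate}
\item $F$ permutes the $D_p$, acts as a rotation in the charts, and each first return map has a bounded type rotation number;
\item each cycle of disks contains exactly one critical point, and this point is simple;
\item every other critical point has a finite orbit disjoint from $\MD$.
\end{enumerate}
For a rational map, the $D_p$ are understood to be closed Siegel disks with linearizing charts.

Let $Q$ be the union of the orbits of the critical values outside $\MD$. Put
\[
P=A\sqcup Q,\qquad m=\#P,\qquad X_F=S^2\setminus(\MD\cup Q),
\]
and $D_q=\{q\}$ for $q\in Q$. Two simple Siegel maps $F$ and $G$ are \textit{equivalent} if $\psi_0\circ F=G\circ\psi_1$ for orientation-preserving homeomorphisms $\psi_0,\psi_1$ that are isotopic rel $\MD\cup Q$. Here $\psi_0$ must match the sets $D_p$ of the two maps and be a rotation in the charts.

A simple closed curve in $X_F$ is \textit{non-peripheral} if each of its sides contains at least two of the $D_p$, $p\in P$. A \textit{multicurve} $\Gamma$ is a family of disjoint, pairwise non-homotopic, non-peripheral curves. Its matrix $T_\Gamma$ has $(\gamma,\gamma')$ entry $\sum_\delta1/\deg(F|_\delta)$, summed over the components $\delta$ of $F^{-1}(\gamma')$ homotopic to $\gamma$. We call $\Gamma$ a \textit{Thurston obstruction} if $T_\Gamma$ has spectral radius at least one.

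An \textit{arc} is a simple path with endpoints on $\partial\MD$ and interior in $X_F$. It is \textit{essential} if it is not homotopic into $\partial\MD$ with fixed endpoints. A \textit{ladder} of length $n$ is a sequence of disjoint essential arcs $\alpha_0,\dots,\alpha_n$ such that each $\alpha_{j+1}$ is homotopic, with fixed endpoints, to a lift of $\alpha_j$ under $F$. This notion is modelled on the pulled-off constant of \cite{DL25}. Equivalences preserve both Thurston obstructions and ladders.

We say that $F$ is \textit{resonant} if two of its cycles of disks have the same period and opposite rotation numbers modulo $\Z$.

\begin{thmx}\label{thm:A}
A simple Siegel map $F$ with $m\ge3$ is equivalent to a rational map if and only if it has no Thurston obstruction and the lengths of its ladders are bounded. The condition on ladders can be omitted if $F$ is not resonant, or if $F$ has degree two.
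\end{thmx}

If $m=2$, then $d=2$, and one is in the classical situation of a Siegel polynomial or of Theorem \ref{thm:YZ}. In Wang's example, the external rays joining the two Siegel disks form ladders of every length. Theorem \ref{thm:A} does not treat several critical points in one cycle of disks, which \cite{Zha08} allows for a single fixed disk. We also do not discuss uniqueness.

Let $f_\pm$ be monic quadratic polynomials with locally connected filled Julia sets $K_\pm$. Compactify each dynamical plane by a circle at infinity, and glue the two circles by $t\mapsto-t$. The resulting map of the sphere is the \textit{formal mating}. The external rays of angles $t$ and $-t$, with their landing points, form a closed arc $R_t$. The arcs $R_t$ generate the \textit{ray equivalence}.

As in \cite{YZ01}, a quadratic rational map $f$ is a \textit{conformal mating} of $f_\pm$ if there are continuous semiconjugacies $K_\pm\to\EC$ from $f_\pm$ to $f$ that are conformal in the interiors, together cover $\EC$, and identify two points exactly when they are ray equivalent.

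\begin{thmx}\label{thm:B}
Let $f_\pm(z)=z^2+c_\pm$ have cycles of bounded type Siegel disks, of arbitrary periods. Then $f_+$ and $f_-$ are conformally mateable if and only if $c_+$ and $c_-$ are neither in conjugate limbs of the Mandelbrot set nor complex conjugate points of the main cardioid.
\end{thmx}

\subsection{Idea of the proof}

We build on the premodel of Yang, Zhang and Zhang \cite{YZZ26}, which refines the Ghys-like models of Ch\'eritat and Epstein (see \cite{CE18}). They take a round disk $V$ with the critical value of $ze^z$ on its boundary, and a univalent preimage $U$ of $V$. Precomposing $ze^z$ with a conformal map between the exteriors of $V$ and $U$ makes $\partial V$ an invariant circle. Their key step is to regard the position of this circle as the unknown. They solve for it, together with the rotation number, by a winding number computed on very small circles.

This construction needs no symmetric global model, so it can be carried out on several circles at once. We prescribe round disks $V_p$ and realize $F$ by a rational map with critical values on their boundaries. We then ask that the complement of the preimages $U_p$ be conformally the same as the complement of the $V_p$, and that the rotation numbers be correct. This is a finite system of equations, which we deform by inserting cylinders of modulus $M$. For large $M$ the circles are small, and Thurston's theorem shows that the Brouwer degree is $\pm1$.

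The main task is to keep the solutions from degenerating as $M$ decreases to $0$. In \cite{YZZ26}, a circle that approaches the fixed asymptotic value has rotation number close to zero. In our setting the circles may approach one another. A boundary Schwarz lemma shows that the circle maps are then almost isometries, and that they respect the pairing of boundary points facing each other. This forces resonance and produces ladders.

The use of thin rectangles in degenerating surfaces goes back to Kahn \cite{Kah06}. Our estimate for short curves follows \cite{DH93} and \cite{CT11}. The passage to conformal matings follows the scheme of Rees and Shishikura \cite{Shi00}, with the shrinking theorem of \cite{WYZZ} in place of expansion.

\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec:proofs} sets up the premodel and derives both theorems from the Main Lemma, which asserts that suitable circles exist. Section \ref{sec:circles} proves that lemma.

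\medskip
\noindent\textbf{Notations.}
The cycles of disks are numbered $j=1,\dots,k$, with rotation numbers $\theta_j$ and critical points $c_j$. We define $p^+$ by $F(D_p)=D_{p^+}$. For $p\in A$, we put $d_p=2$ if $D_p$ contains a critical point and $d_p=1$ otherwise. If $d_p=2$, then a second preimage of $D_{p^+}$ touches $D_p$ at the critical point, and we call it the \textit{bubble}. Diameters are spherical. The modulus of a flat cylinder is its height divided by its circumference.

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Some basic properties}

Let $Z\subset\EC$ be a domain with finitely many, and at least three, complementary components. We give $Z$ its hyperbolic metric. If a complementary component $E$ is not a point, let $L(E)$ be the length of the closed geodesic around $E$. The annulus between $E$ and this geodesic is the \textit{funnel} of $E$, and it has modulus $\pi/(2L(E))$. For a point we put $L(E)=0$. The \textit{core} of $Z$ is the complement of the funnels.

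Let $S=\{0<\im\zeta<\pi\}$. If $\partial E$ is a Jordan curve and $x\in\partial E$, there is a unique universal covering $\Pi_x:S\to Z$ that extends continuously to a covering $\R\to\partial E$ with $\Pi_x(0)=x$. It has period $L(E)$. The images of vertical segments are called \textit{vertical}, and $\hat x=\Pi_x(i\pi/2)$ lies on the closed geodesic. Lebesgue measure on one period projects to a measure $\mu_Z$ on $\partial E$, independent of $x$.

We use the following form of the collar lemma. In the homotopy class of a simple closed geodesic of length $l$, disjoint annuli have total modulus at most $\pi/l$, and some annulus has modulus at least $\pi/l-1$.

Identify $P$ with the set formed by $Q$ and the centers of the disks. For each $j$, precompose $F$ with a homeomorphism supported near the disk containing $c_j$ that moves its center to $c_j$. Postcompose with one supported near the image disk that moves $F(c_j)$ to the center. The result is a covering $F_b$ with postcritical set $P$, called the \textit{blow-down} of $F$. It has a periodic critical point, and its multicurves and matrices are those of $F$.

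\begin{thm}[{\cite{DH93}, \cite[Theorem B.4]{McM94}}]\label{thm:Thurston}
\textup{(a)} If $F_b$ has no Thurston obstruction, then it is Thurston equivalent to a rational map. Its pullback map $\sigma$ on the Teichm\"uller space $\MT$ of $(S^2,P)$ has a unique fixed point $\tau_0$ and does not increase the Teichm\"uller distance $d_\MT$.

\textup{(b)} For a rational map that is not a Latt\`es map, every multicurve avoiding the postcritical set and the rotation domains has spectral radius less than one.
\end{thm}

\begin{thm}[Herman--\'Swi\k{a}tek, see \cite{Swi98}]\label{thm:HS}
A real-analytic circle homeomorphism with a critical point and a bounded type rotation number is quasisymmetrically conjugate to a rotation.
\end{thm}

\begin{thm}[{\cite[Main Lemma]{WYZZ}}]\label{thm:shrink}
Let $f$ be a rational map with a fixed bounded type Siegel disk $\Delta$ and postcritical set $\mathcal P$. Suppose that $\mathcal P\setminus\partial\Delta$ is at positive distance from $\partial\Delta$. If $W\subset\EC\setminus\overline\Delta$ is a Jordan domain with $\emptyset\ne\overline W\cap\mathcal P\subset\partial\Delta$, then the diameters of the components of $f^{-n}(W)$ tend to zero uniformly.
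\end{thm}

Let $f$ be a rational simple Siegel map. A \textit{patch} is a Jordan domain $W\subset X_f$ whose closure meets $\MD\cup Q$ in an arc of a single $\partial D_p$. The patches, with their open boundary arcs, form an open cover of $X_f\cup\partial\MD$. Applying Theorem \ref{thm:shrink} to an iterate of $f$ gives the following.

\begin{cor}\label{cor:shrink}
For each patch $W$, the diameters of the components of $f^{-n}(W)$ tend to zero uniformly.
\end{cor}

\subsection{Construction of the premodel}

Fix a simple Siegel map $F$ with $m\ge3$. A \textit{configuration} is a family of disjoint sets $V_p\subset\EC$, which are closed round disks for $p\in A$ and points for $p\in Q$, together with a \textit{marking}. The marking is an isotopy class of label-preserving and orientation-preserving homeomorphisms
\[
X_F\to X:=\EC\setminus\bigcup_{p\in P}V_p .
\]
Let $\MX$ be the space of configurations modulo M\"obius maps.

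Choose a point $v_j$ on the circle corresponding to $F(c_j)$, for each $j$. Represent the marking by a homeomorphism $\psi:S^2\to\EC$ with $\psi(D_p)=V_p$ and $\psi(F(c_j))=v_j$. By the uniformization theorem,
\begin{equation}\label{eq:lift}
\psi\circ F=g\circ\psi'
\end{equation}
for a homeomorphism $\psi'$ and a rational map $g$. Let $E_p$ be the component of $g^{-1}(V_{p^+})$ containing $\psi'(D_p)$. Up to a M\"obius change of the variable, $g$ and the $E_p$ do not depend on the representative $\psi$.

If $p\in A$ and $d_p=2$, then $E_p$ consists of two closed Jordan domains touching at a critical point. We call them \textit{lobes} and choose one of them as $U_p$. In all other cases we put $U_p=E_p$. The domain
\[
X':=\EC\setminus\bigcup_{p\in P}U_p
\]
inherits a marking from $\psi'$, and $Y:=g^{-1}(X)\subset X'$.

Let $\MN$ be the space of all these choices: the configuration, the points $v_j$ and the lobes. A \textit{premodel} is a point of $\MN$ together with a homeomorphism $\phi:\overline X\to\overline{X'}$ that respects the markings and has the following property. The maps
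\[
h:=g\circ\phi:\partial V_p\to\partial V_{p^+}\qquad(p\in A)
\]
are real-analytic, and their first return maps are critical circle maps with rotation numbers $\theta_j$. The premodel is \textit{conformal} if $\phi$ is conformal in $X$.

\begin{mainL}
Suppose that $F$ has no Thurston obstruction. If the lengths of its ladders are bounded, or $F$ is not resonant, or $d=2$, then $F$ has a conformal premodel.
\end{mainL}

\begin{lem}\label{lem:equiv}
For every premodel, $g\circ\phi$ extends to a simple Siegel map $G$ equivalent to $F$. If the premodel is conformal, then $G$ is conjugate to a rational simple Siegel map.
\end{lem}

\begin{proof}
By Theorem \ref{thm:HS}, there are quasisymmetric maps $\partial V_p\to\partial\D$ in which $h$ acts by rotations. Extend them quasiconformally to charts $V_p\to\overline\D$, and define $G$ on $V_p$ as the same rotation in these charts. Extend $\phi$ to $V_p$ by $(g|_{U_p})^{-1}\circ G$. Then $G=g\circ\phi$ on the whole sphere, and $G$ is a simple Siegel map.

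Since the rotation numbers agree, we can choose $\psi$ in \eqref{eq:lift} so that on $\MD$ it conjugates $F$ to $G$ and is a rotation in the charts. Put $\psi_1=\phi^{-1}\circ\psi'$, so that $\psi\circ F=G\circ\psi_1$.

Let $\tw_p$ be the Dehn twist around $D_p$. If $d_p=2$, then $\tw_{p^+}$ lifts to a half twist that interchanges $D_p$ with its bubble. After composing $\psi$ with some of these twists, we may therefore assume that $\psi'(D_p)=U_p$ for all $p$. Then $\psi_1=\psi$ on $\MD\cup Q$. As $\phi$ respects the markings, $\psi^{-1}\psi_1$ is isotopic rel $\MD\cup Q$ to a product $\prod\tw_p^{n_p}$.

Now compose $\psi$ with $\prod\tw_p^{k_p}$, where $d_p$ divides $k_{p^+}$. Up to isotopy rel $\MD\cup Q$, this composes $\psi_1$ with $\prod\tw_p^{k_{p^+}/d_p}$. So we need integers with
\[
k_p=n_p+k_{p^+}/d_p\qquad(p\in A).
\]
In each cycle these equations are solved by taking $k=2\sum n_p$ at the disk containing the critical value, with the sum over that cycle. Hence $G$ is equivalent to $F$.

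If $\phi$ is conformal, then $G$ is quasiregular, and holomorphic outside the disks. Pull back the standard complex structure to the disks by the charts, and then to their iterated preimages by $G$. Use the standard structure elsewhere. This structure is invariant and has bounded dilatation, so the measurable Riemann mapping theorem conjugates $G$ to a rational map. The disks become rotation domains. They are entire Siegel disks, because each cycle has a critical point on its boundary.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The sufficiency, including the last assertion, follows from the Main Lemma and Lemma \ref{lem:equiv}. Conversely, let $f$ be a rational simple Siegel map and $X=X_f$. By Theorem \ref{thm:Thurston}(b), $f$ has no Thurston obstruction. It remains to bound its ladders.

Let $\alpha$ be an essential arc from $x$ to $y$. Its \textit{straightening} is the homotopic path made of the vertical segment from $x$ to $\hat x$, a geodesic segment in the core, and the vertical segment from $\hat y$ to $y$. Let $|\alpha|$ be the length of the middle segment. This segment is simple because $\alpha$ is, so it cannot go deep into a cusp. Hence it lies in a compact set $K\subset X$ independent of $\alpha$.

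The inclusion $f^{-1}(X)\to X$ contracts the hyperbolic metric by a factor $\lambda<1$ on $f^{-1}(K)$. The lifts of the vertical segments form a compact family. Therefore every ladder satisfies
\[
|\alpha_{j+1}|\le\lambda|\alpha_j|+O(1),
\]
where the constants depend only on $f$.

Disjoint essential arcs fall into at most $3m-6$ isotopy classes when their endpoints may slide. So in a long ladder there are $i<j\le3m-6$ such that $\alpha_i$ and $\alpha_j$, with two subarcs of $\partial\MD$, bound a rectangle in $X$. Then
\[
|\alpha_i|\le|\alpha_j|+O(1)\le\lambda|\alpha_i|+O(1),
\]
so $|\alpha_i|=O(1)$. Thus the straightening of $\alpha_i$ can be cut into a bounded number of pieces, each lying in a patch from a fixed finite family.

The arc $\alpha_{i+n}$ is homotopic to a lift of this straightening under $f^n$. By Corollary \ref{cor:shrink}, the diameter of that lift tends to zero with $n$, uniformly over all ladders. A sufficiently small path with endpoints on $\partial\MD$ is inessential, so $n$ is bounded.
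\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

The two exceptional cases in Theorem \ref{thm:B} are known to be non-mateable \cite[\S1]{YZ01}. By Theorem \ref{thm:YZ}, we may assume that the periods are not both one and that $c_\pm$ are not in conjugate limbs.

The Julia sets of $f_\pm$ are locally connected by \cite[Main Theorem]{WYZZ}. The closed Siegel disks in a cycle are disjoint. Indeed, a common boundary point of two of them would have a dense orbit in both boundaries, and then the two disks would fill the sphere. So the formal mating $F$ is a simple Siegel map with $Q=\emptyset$, $d=2$ and $m\ge3$.

\begin{lem}\label{lem:unobstructed}
The formal mating $F$ has no Thurston obstruction.
\end{lem}

\begin{proof}
Let $f$ be either polynomial. Its blow-down $f_b$ is a topological polynomial with periodic critical points. By the Berstein--Levy theorem \cite{Lev85}, it is Thurston equivalent to a polynomial $f^0=z^2+c^0$.

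Apply the twisting argument of Lemma \ref{lem:equiv} at infinity, where the local degree is two. It shows that the equivalence $(\chi_0,\chi_1)$ can be chosen to respect the B\"ottcher coordinates near infinity, with an isotopy that is constant there. Hence $F_b$ is equivalent to the formal mating of $f^0_+$ and $f^0_-$.

If the period is one, then $c^0=0$. Otherwise $f$ lies in some limb, and the cycle of rays characterizing this limb lands at a fixed point (see \cite{Mil00}). These rays and their landing point form an invariant star disjoint from the closed Siegel disks. We may assume that $f_b=f$ on this star.

Let $\chi_n$ be the successive lifts of $\chi_0$. The image of the star under $\chi_n$ consists of the rays of $f^0$ with the same angles, down to a potential of order $2^{-n}$, and of an $n$-th pullback of a fixed compact tree. The tree avoids the postcritical set of the hyperbolic map $f^0$, so its pullbacks shrink. Thus these rays of $f^0$ land together, and $c^0$ lies in the same limb as $f$.

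So $c^0_\pm$ are not in conjugate limbs. By the theorem of Rees and Tan \cite{Tan92}, the formal mating of $f^0_\pm$ is equivalent to a rational map. Now apply Theorem \ref{thm:Thurston}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Lemma \ref{lem:unobstructed} and Theorem \ref{thm:A}, $F$ is equivalent to a rational map $f$. Lifting the isotopy repeatedly gives homeomorphisms $\psi_s$, continuous in $s\ge0$, with $\psi_s\circ F=f\circ\psi_{s+1}$. For $s\ge n$ they all agree on $F^{-n}(\MD)$, and they are conformal in its interior.

Fix finitely many patches and $\delta>0$ such that every connected subset of $X_f$ of diameter less than $\delta$ lies in one of them. The \textit{size} of a path in $X_f$ is the least number of pieces into which it can be cut so that each lies in one of these patches. By Corollary \ref{cor:shrink}, there are $\varepsilon_n\to0$ such that a lift under $f^n$ of a path of size $l$ has diameter at most $l\varepsilon_n$.

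\smallskip
\textit{Convergence.} Choose $N$ with $2\varepsilon_N<\delta$. A lift under $f^N$ of a path of size $l$ then has size at most $l/2+1$. Let $l(T)$ be the supremum of the sizes of the tracks $s\mapsto\psi_s(x)$, $0\le s\le T$, over $x\in X_F$. It is finite by uniform continuity. The track of $x$ over $[N,N+T]$ is a lift of the track of $F^N(x)$ over $[0,T]$, so
\[
l(N+T)\le l(N)+l(T)/2+1 .
\]
Hence $l(T)$ is bounded, and the tracks over $[n,\infty)$ have diameter $O(\varepsilon_n)$.

Therefore $\psi_s$ converges uniformly to a surjection $\psi$ with $\psi\circ F=f\circ\psi$. Its fibers are connected, since it is a uniform limit of homeomorphisms. On the interiors of $K_\pm$ it is conformal, and the fibers through these points are single points.

\smallskip
\textit{Rays are collapsed.} The arcs $R_t$ depend continuously on $t$, so the paths $\psi_0(R_t)$, without their endpoints, have uniformly bounded size. Since $\psi_n(R_t)$ is a lift of $\psi_0(R_{2^nt})$ under $f^n$, the map $\psi$ is constant on $R_t$. The $R_t$ cover the complement of the interiors of $K_\pm$. So every other fiber is a connected union of arcs $R_t$. It suffices to show that this union is finite, for then it is a single ray class.

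\smallskip
\textit{Fibers are finite unions.} Let $e_t$ be the point of $R_t$ on the equator, and put $\beta_t(s)=\psi_s(e_t)$. Then
\[
f^n(\beta_t(s+n))=\beta_{2^nt}(s).
\]
By uniform convergence, there are $s_0$ and a partition of the circle into $r$ arcs $I$ such that each set $\{\beta_t(s):t\in I,\ s\ge s_0\}$ lies in a patch $W_I$.

Suppose that $2r+1$ distinct angles satisfy $\psi(R_t)=z$. Given $n$, three of them have $2^nt$ in the same arc $I$. Their tails $\beta_t([s_0+n,\infty))$ lie in components of $f^{-n}(W_I)$ that have $z$ in their closures. The orbit of $z$ meets the critical set at most once, so there are at most two such components. Hence two of the angles, $t$ and $t'$, have their tails in the same component $W'$.

Let $t''$ be the angle with $2^nt''=2^nt'$ that lies in the same $n$-th preimage of $I$ as $t$. By connectedness, the tail of $t''$ also lies in $W'$. Since $f^n$ is injective on $W'$, the tails of $t'$ and $t''$ coincide. As each $\psi_s$ is injective, $t'=t''$. Thus $|t-t'|\le2^{-n}$, which is impossible for large $n$.

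So the restrictions of $\psi$ to $K_\pm$ exhibit $f$ as a conformal mating.
\end{proof}

\section{The round circles for the premodel}\label{sec:circles}

Throughout this section, $F$ is a simple Siegel map with $m\ge3$ and no Thurston obstruction.

\subsection{The reduction}

Fix three labels in $P$. Each configuration has a unique representative in which the corresponding sets $V_p$ are centered at $0$, $1$ and $\infty$. The centers of all the $V_p$, with the marking, define a point $\tau(X)\in\MT$. For $p\in A$, let $r_p$ be the radius of $V_p$ and put
\[
y_p(X)=\frac1{2\pi}\log\frac1{r_p}.
\]
At $\infty$ we measure radii and angles in the coordinate $1/z$. The pair $(\tau,y)$ identifies $\MX$ with an open subset of $\MT\times\R^A$.

By Teichm\"uller's theorem, we may identify $\MT$ with a normed space of dimension $2m-6$ in which $|\tau|=d_\MT(\tau,\tau_0)$. The space $\MN$ is a finite covering of $\MX\times(\R/\Z)^k$, so it is an oriented manifold. We write $L_p(X)=L(V_p)$ and $L_p(X')=L(U_p)$. The Schwarz lemma for $Y\subset X'$ gives
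\begin{equation}\label{eq:LL}
L_p(X')\le d_pL_{p^+}(X).
\end{equation}

Let $\xi\in\MN$ and $M\ge0$. Attach to each curve $\partial U_p$, $p\in A$, a flat cylinder of modulus $M$, using $\mu_{X'}$ as arc length. The coverings $\Pi'_x:S\to X'$ then extend to the strip $\{-ML_p(X')<\im\zeta<\pi\}$. By Koebe's theorem, the enlarged surface is conformally equivalent to a unique configuration $X''\in\MX$, with disks $V_p''$.

Following the verticals across the cylinder and then applying $g$ gives homeomorphisms
\[
h:\partial V_p''\to\partial V_{p^+}.
\]
They are real-analytic, by Schwarz reflection applied to $g\circ\Pi'_x$. If $d_p=2$, there is one critical point, which is cubic because $X'$ has angle $3\pi/2$ at the corner of $U_p$. Identify $\partial V_p''$ with $\partial V_p$ by the angle coordinate, and let $\rho_j\in\R/\Z$ be the rotation number of the composition around the $j$-th cycle. Define
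\[
\Xi_M(\xi)=\big(\tau(X)-\tau(X''),\ y(X)-y(X''),\ (\rho_j-\theta_j)_j\big).
\]
The target $\MT\times\R^A\times(\R/\Z)^k$ has the same dimension as $\MN$.

This map is continuous in $(\xi,M)$. Indeed, $g$ and the parametrized curves $\partial U_p$ depend continuously on $\xi$. By kernel convergence, Rad\'o's theorem and the uniqueness in Koebe's theorem, so does the uniformization of $X'$ by a circle domain, up to the boundary. On a circle domain the coverings $\Pi_x$ extend by reflection and vary continuously, so attaching the cylinders is continuous too.

We call $(\xi,M)$ a \textit{solution} if $\Xi_M(\xi)=0$. For a solution we regard $Y\subset X'\subset X''=X$. Let $\phi:\overline X\to\overline{X'}$ push each cylinder into the adjacent funnel of $X'$ along the verticals. This makes every solution a premodel. For $M=0$ we take for $\phi$ the conformal identification of $X$ with $X'$. So the Main Lemma amounts to finding a solution with $M=0$.

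\subsection{The parameters with short boundary geodesics}

\begin{lem}\label{lem:tools}
Let $Z$ have $N\ge3$ complementary components, all with $L\le L^*$.
\begin{enumerate}
\item[(a)] Let $\mathcal A\subset\EC$ be an annulus, each side of which meets at least two components of $\EC\setminus Z$. Then $\mathcal A\cap Z$ contains at most $N+1$ disjoint annuli, essential in $\mathcal A$, with total modulus at least $\operatorname{mod}\mathcal A-2NL^*/\pi$.
\item[(b)] Let $e_1,e_2:Z\to\EC$ be conformal embeddings, and choose a point in each complementary component of both images. Some $K$-quasiconformal map of $\EC$ agrees with $e_2\circ e_1^{-1}$ on the image of the core and matches the chosen points. Here $K$ depends only on $L^*$ and tends to $1$ as $L^*\to0$.
\item[(c)] Suppose that the complementary components contain points at mutual distance at least $\eta$. Then their mutual distances are bounded below, and each non-degenerate component $E$ satisfies
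\[
\frac{\pi}{L(E)}=\frac1{2\pi}\log\frac1{\diam E}+O(1).
\]
The constants depend only on $\eta$ and $L^*$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) View $\mathcal A$ as a flat cylinder of circumference one. The heights at which a non-degenerate component $E$ meets $\mathcal A$ form an interval, say of length $H$. The complement of the union of $E$ and its funnel is a continuum meeting both sides of $\mathcal A$. So every horizontal circle at these heights crosses the funnel. These circles have extremal length $1/H$, whence $\pi/(2L^*)\le1/H$. Now remove from $\mathcal A$ the heights met by the $N$ components.

(b) For a given funnel, let $\Omega_i$ be the Jordan domain that is bounded by the $e_i$-image of its geodesic and contains the image of the funnel. Map $\Omega_i$ conformally onto $\D$, sending the chosen point to $0$. By Gr\"otzsch's theorem, the image of the funnel contains an annulus $\{r<|z|<1\}$, where $r=r(L^*)$ tends to $0$ with $L^*$.

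By reflection, the transition map is univalent on $\{r<|z|<1/r\}$, omits $0$ and $\infty$, and preserves the unit circle. By normality, it is bi-Lipschitz on the circle, with a constant that depends only on $r$ and tends to $1$ as $r\to0$. Extend it radially to $\D$.

(c) The funnel separates $E$ from the other components, whose union has diameter at least $\eta$. By Teichm\"uller's estimate for separating annuli, their distance from $E$ is at least a constant times $\diam E$. Two nearby components would therefore both be small, contradicting the choice of $\eta$. A round annulus around $E$ now gives the lower bound for $\pi/L(E)$. The same estimate, applied to an annulus of modulus at least $\pi/L(E)-1$, gives the upper bound.
\end{proof}

Define a linear map of $\R^A$ by $(By)_p=y_{p^+}/d_p$. Its spectral radius is less than one. Let $\mathbf 1=(1,\dots,1)$.

\begin{lem}\label{lem:asymp}
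Let $\xi\in\MN$ and $M\ge0$, and suppose that $L_p(X)\le L^*$ for all $p$. Then
\begin{equation}\label{eq:tau}
d_\MT\big(\tau(X''),\sigma(\tau(X))\big)\le\delta(L^*),
\end{equation}
where $\delta(L^*)\to0$ as $L^*\to0$. If $\tau(X)$ lies in a compact set $\mathcal K$, then
\begin{equation}\label{eq:y}
y(X'')=By(X)+M\mathbf 1+O(1),
\end{equation}
with a constant depending only on $\mathcal K$ and $L^*$.
\end{lem}

\begin{proof}
Let $\tau^*\in\MT$ be obtained from $\tau(X)$ by marking each $v_j$ instead of the center of its disk. Then $\sigma(\tau^*)$ is the domain of $g$, marked at points $u_p\in U_p$. Lemma \ref{lem:tools}(b), applied to $X$, bounds $d_\MT(\tau^*,\tau(X))$. Applied to $X'$, using \eqref{eq:LL}, it bounds $d_\MT(\sigma(\tau^*),\tau(X''))$. Since $\sigma$ does not increase distances, \eqref{eq:tau} follows.

Suppose that $\tau(X)\in\mathcal K$. Then all these points of $\MT$ lie in a compact set. With three of the $u_p$ at $0,1,\infty$, the map $g$ ranges in a compact family, with local degree $d_p$ at $u_p$ for $p\in A$. Hence $\diam U_p$ is comparable to $(\diam V_{p^+})^{1/d_p}$. Lemma \ref{lem:tools}(c) gives
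\[
\frac\pi{L_p(X)}=y_p(X)+O(1),\qquad
\frac\pi{L_p(X')}=\frac{y_{p^+}(X)}{d_p}+O(1).
\]

Next, cap $X'$ with half-infinite cylinders. This gives a sphere containing both $X'$ and $X''$. By Lemma \ref{lem:tools}(b), it can be normalized so that the centers of the caps and the punctures are uniformly separated. Each cap is the disk $\{|z|\le1\}$ in a conformal coordinate, and the corresponding hole of $X''$ is $\{|z|\le e^{-2\pi M}\}$.

The coordinate extends across the funnel to a definitely larger disk, which omits the other marked points. By Koebe's distortion theorem, the ratio of the two diameters is comparable to $e^{-2\pi M}$. Lemma \ref{lem:tools}(c) then gives
\[
\frac\pi{L_p(X'')}=\frac\pi{L_p(X')}+M+O(1).
\]
Since $\pi/L_p(X'')=y_p(X'')+O(1)$ as before, \eqref{eq:y} follows.
\end{proof}

\begin{prop}\label{prop:compact}
For the solutions with $\max_pL_p(X)\le L^*$, the points $\tau(X)$ lie in a compact set independent of $M$. Those with $M\le M_0$ form a relatively compact subset of $\MN\times[0,M_0]$.
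\end{prop}

\begin{proof}
\textit{No curve is pinched.} Let $\varepsilon_0$ be so small that primitive closed geodesics of length less than $\varepsilon_0$ are simple and disjoint on any hyperbolic surface. Let $\Gamma$ be the multicurve of such geodesics in $X$ that are non-peripheral. Put $w(\gamma)=\pi/l_X(\gamma)$, where $l_X$ denotes length.

For $\gamma\in\Gamma$, take an annulus in its class with modulus at least $w(\gamma)-1$. The domain $Y\subset X$ has at most $dm$ complementary components, all with $L\le dL^*$. The sets $V_p$ lie in distinct ones. By Lemma \ref{lem:tools}(a), the annulus contains a bounded number of disjoint annuli in $Y$, homotopic to $\gamma$ in $X$, with total modulus at least $w(\gamma)-O(1)$.

Group these annuli by their geodesics $\gamma_Y$ in $Y$. Each group has total modulus at most $\pi/l_Y(\gamma_Y)$. If $l_Y(\gamma_Y)<\varepsilon_0$, then $g(\gamma_Y)$ is a short simple geodesic $\gamma'$. It is non-peripheral, since otherwise $\gamma_Y$ would be peripheral in $Y$. In this case $\pi/l_Y(\gamma_Y)=w(\gamma')/\deg(g|_{\gamma_Y})$. The other groups contribute $O(1)$. Therefore
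\[
w\le T_\Gamma w+O(1).
\]
Only finitely many matrices $T_\Gamma$ can occur, and all have spectral radius less than one. So $w$ is bounded.

By Lemma \ref{lem:tools}(a) for $X$, a short geodesic on the punctured sphere $\tau(X)$ would give a non-peripheral annulus of large modulus in $X$. Hence $\tau(X)$ lies in a fixed thick part of $\MT$.

\smallskip
\textit{The marking is bounded.} The pure mapping classes that lift under $F_b$ to pure mapping classes form a subgroup $H$ of finite index. Lifting is a homomorphism $\beta\mapsto\hat\beta$ with $\sigma\circ\beta=\hat\beta\circ\sigma$ (see \cite{KPS16}). By Mumford's compactness theorem, $\tau(X)=\beta\tau'$ with $\beta\in H$ and $\tau'$ in a fixed compact set. By \eqref{eq:tau},
\[
d_\MT\big(\tau',\beta^{-1}\hat\beta\,\sigma(\tau')\big)\le\delta(L^*).
\]
The action is properly discontinuous, so $\beta^{-1}\hat\beta$ takes finitely many values.

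If $\beta_1$ and $\beta_2$ give the same value, then $\beta_2\beta_1^{-1}$ equals its own lift. It then commutes with $\sigma$ and fixes $\tau_0$. The stabilizer of $\tau_0$ is finite, so only finitely many $\beta$ occur. This proves the first assertion.

Finally, \eqref{eq:y} gives $(I-B)y=M\mathbf 1+O(1)$, so $y$ is bounded when $M\le M_0$. By Lemma \ref{lem:tools}(c), the sets $V_p$ stay a definite distance apart. Thus $X$ lies in a compact subset of $\MX$, and $\MN\to\MX$ is proper.
\end{proof}

\subsection{The sufficiently small circles}

\begin{prop}\label{prop:small}
For all large $M$, the zero set of $\Xi_M$ is compact and $\deg(\Xi_M,0)=\pm1$.
\end{prop}

\begin{proof}
Let $R$ exceed the constant in \eqref{eq:y} for $\mathcal K=\{|\tau|\le1\}$ and $L^*=1$, and put
\[
\mathcal B_M=\{(\tau,y):|\tau|\le1,\ \|(I-B)y-M\mathbf 1\|_\infty\le R\}.
\]
On $\mathcal B_M$ we have $y_p\ge M-R$ once $M\ge R$. So for large $M$ it is a closed cell in $\MX$, on which the $L_p$ are uniformly small.

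Every solution has $L_p(X)\le\pi/M$, because $X$ contains the cylinders. By Proposition \ref{prop:compact} and \eqref{eq:tau}, its point $\tau$ lies in a fixed compact set, and $d_\MT(\tau,\sigma\tau)\to0$ as $M\to\infty$. Hence $\tau\to\tau_0$. By \eqref{eq:y}, for large $M$ all solutions lie over the interior of $\mathcal B_M$.

If $|\tau|=1$, then $|\sigma\tau|\le1$ and $\sigma\tau\ne\tau$. So $\tau-t\sigma\tau$ is bounded away from zero for $0\le t\le1$. By \eqref{eq:tau} and \eqref{eq:y}, the straight-line homotopy from the first two components of $\Xi_M$ to
\[
(\tau,\ (I-B)y-M\mathbf 1)
\]
has no zero over $\partial\mathcal B_M$. This last map has degree $\pm1$ on $\mathcal B_M$.

When $v_j$ goes once around its circle, the two lobes at the $j$-th critical point are exchanged, and the other lobes return to themselves. So the part of $\MN$ over $\mathcal B_M$ is $\mathcal B_M\times(\R/2\Z)^k$. Since $\mathcal B_M$ is contractible, it remains to show that $(\rho_j)_j$ has degree $\pm1$ on one fiber.

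Let $v_j$ make two turns, with everything else fixed. Normalize $g$ as in Lemma \ref{lem:asymp}. As the disks are very small, $g$ and the points $u_p$ hardly move. By normality, the embedding $X'\to X''$ is close to the identity outside fixed small neighborhoods of the $u_p$.

Consider a point $a\in\partial U_p$ that moves continuously along a closed loop. Its vertical projection to $\partial V_p''$ turns as many times as $a$ turns around an interior point of $U_p$. To see this, join $a$ to a fixed nearby point outside that neighborhood and count the twists acquired by the joining path. The loop of maps $h:\partial V_p''\to\partial V_{p^+}$ therefore has winding number
\[
(\text{turns of }g(a)\text{ on }\partial V_{p^+})-(\text{turns of }a\text{ around }U_p).
\]
If $d_p=1$, then $g$ is almost affine near $u_p$, and this difference is zero. If $d_p=2$, take $a=u_p$. Then $U_p$ is close to one half of a small lemniscate with vertex $a$, whose axis turns at half the speed of the critical value $g(a)$. The difference is $2-1=1$ in the $j$-th cycle, and zero in the other cycles.

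Winding numbers of loops of circle homeomorphisms add under composition, and they equal the winding numbers of the rotation number. So $\rho_j$ makes one turn and the other $\rho_i$ make none. The degree on the fiber is $\pm1$.
\end{proof}

\subsection{The parameters with long boundary geodesics}

For a solution we write $\mu=\mu_X$ and regard $h$ as a homeomorphism of the union of the circles $\partial V_p$. Let
\[
\omega=\frac{d\mu}{d(h^*\mu)}.
\]

\begin{lem}\label{lem:isometry}
There is a constant $C_0$ such that every solution satisfies
\begin{equation}\label{eq:TV}
\int|\omega-1|\,d(h^*\mu)\le C_0 .
\end{equation}
Moreover, consider a sequence of solutions with boundary points $x_n$. Suppose that $\omega(x_n)\to1$, and that the $\mu$-distance from $h(x_n)$ to the critical value on its circle, if there is one, tends to infinity. Then there are holomorphic maps $H_n:S\to S$, converging locally uniformly to the identity, such that $\Pi_{x_n}\circ H_n$ takes values in $Y$ and
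\begin{equation}\label{eq:H}
g\circ\Pi_{x_n}\circ H_n=\Pi_{h(x_n)}.
\end{equation}
\end{lem}

\begin{proof}
We use the following boundary Schwarz lemma. If $J:S\to S$ is holomorphic with real boundary values on $\R$, then $\im J\le\im\zeta$ by the maximum principle. Hence $J'(0)\le1$. By Hopf's lemma, equality holds only for translations.

Let $x\in\partial V_p$, and let $x'\in\partial U_p$ be the other end of its vertical in the cylinder. Assume that $x'$ is not critical, and put $\varepsilon=ML_p(X')$. Since $g:Y\to X$ is a covering and $Y\subset X'\subset X$, there are holomorphic maps $J_1,J_2:S\to S$ fixing the boundary point $0$ such that
\[
g\circ\Pi'_{x'}\circ J_1=\Pi_{h(x)},\qquad
\Pi_x\circ J_2(\zeta)=\Pi'_{x'}\big((1+\varepsilon/\pi)\zeta-i\varepsilon\big).
\]
Then
\begin{equation}\label{eq:omega}
\omega(x)=\frac{J_1'(0)\,J_2'(0)}{1+\varepsilon/\pi}.
\end{equation}
The map $J_2$ is real on $\R$, and so is $J_1$ if $d_p=1$. In that case $\omega\le1$.

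Suppose that $d_p=2$, and let $t$ be the $\mu$-distance from $h(x)$ to the critical value $v$. Then $J_1$ is real on $(-t,t)$. So $\im J_1-\im\zeta$ is at most $\pi$ times the harmonic measure of $\R\setminus(-t,t)$ in $S$. The Poisson kernel of the strip gives
\begin{equation}\label{eq:J1}
J_1'(0)\le1+\frac12\int_{|s|\ge t}\frac{ds}{\cosh s-1}\le1+O(e^{-t})\qquad(t\ge1/2).
\end{equation}

We claim that the subarc of $\partial U_p$ where $t\le1/2$ has bounded $\mu_{X'}$-measure. If $L_{p^+}(X)\le4$, this follows from \eqref{eq:LL}. Otherwise $\Pi_v$ is injective on $\D\cap S$, which it maps into the funnel. By reflection in the round circle $\partial V_{p^+}$, it extends univalently to $\D$. The image meets no $V_q$ other than $V_{p^+}$.

The component of its preimage at the critical point is a disk with coordinate $\sqrt\zeta$. In this coordinate $U_p$ is a quadrant, and the complementary sector lies in $X'$. Uniformize this sector by a half-disk and lift it to $S$. We obtain a holomorphic function that is real on the diameter and has imaginary part between $0$ and $\pi$. By reflection, its derivative is uniformly bounded on compact parts of the diameter. This proves the claim.

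By the claim, \eqref{eq:omega} and \eqref{eq:J1}, the positive part of $\omega-1$ has bounded integral. The integral of $\omega-1$ is zero, because $\mu$ and $h^*\mu$ have the same total mass. This proves \eqref{eq:TV}.

For the sequence in the statement, \eqref{eq:omega} and \eqref{eq:J1} force $\varepsilon\to0$, $J_1'(0)\to1$ and $J_2'(0)\to1$. By reflection, normality and the equality case above, $J_1$ and $J_2$ converge to the identity. Take $H_n=J_2\big((J_1+i\varepsilon)/(1+\varepsilon/\pi)\big)$.
\end{proof}

\begin{prop}\label{prop:long}
Suppose that there is a sequence of solutions $(\xi_n,M_n)$ with $\Lambda_n:=\max_pL_p(X_n)\to\infty$. Then $F$ is resonant, it has ladders of every length, and $d\ge3$.
\end{prop}

\begin{proof}
We pass to subsequences freely. Let $G_n$ be the Siegel map given by Lemma \ref{lem:equiv}, and let $h_n$ be its boundary map.

\smallskip
\textit{Step 1: bands.} The core of $X_n$ has area $2\pi(m-2)$. Fix a small $\varepsilon_0>0$. Consider the points $\hat x$ which, in the universal cover, are not within $\varepsilon_0$ of another lift of a boundary geodesic. The inner normals of length $\varepsilon_0/2$ at these points are disjoint. So these points have bounded total length.

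The other points correspond to common perpendiculars of length less than $\varepsilon_0$ between boundary geodesics. By the collar lemma in the double of the core, these perpendiculars are simple and disjoint. So there are at most $3m-6$ of them.

Seen in $S$ from one of its ends, such a perpendicular corresponds to an interval $(a,b)+i\pi$ that covers a boundary circle. Up to a translation, the strip coordinate belonging to that circle is
\[
\log\frac{e^b+e^\zeta}{-e^a-e^\zeta}=b+i\pi-\zeta+o(1),
\]
where the error tends to zero as $\operatorname{Re}\zeta-a$ and $b-\operatorname{Re}\zeta$ tend to infinity. Apart from bounded parts at its ends, the rectangle over $(a,b)$ projects to two pieces of funnels and the thin part of the core between them. We call this image a \textit{band}. The bands are embedded and disjoint, and their sides cover the boundary circles up to a set of bounded $\mu$-measure.

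Rescale $\mu$ by $1/\Lambda_n$. The circles $\partial V_p$ converge to circles $C_p$, and we let $C$ be the disjoint union of those with positive length. The ends of the bands converge to a finite set $\Sigma\subset C$. Crossing a band defines an involution $\iota$ of $C\setminus\Sigma$, which is an orientation-reversing isometry on each component. If $x_n\to x\notin\Sigma$, then the \textit{opposite point} $y_n=\Pi_{x_n}(i\pi)$ tends to $\iota x$, and
\begin{equation}\label{eq:opp}
\Pi_{y_n}(\zeta)=\Pi_{x_n}(i\pi-\zeta+o(1))
\end{equation}
locally uniformly in $S$. An arc inside a band that joins its two sides is called a \textit{band arc}. It is essential, and it is determined up to homotopy by its endpoints.

By \eqref{eq:TV}, $h_n$ changes the $\mu$-length of any boundary arc by at most $C_0$. So $h_n$ converges to an isometry $h$ of $C$ with $h(C_p)=C_{p^+}$. Its first return maps are rotations with the numbers $\theta_j$. We call the limits in $C$ of the critical values $v_j$ the \textit{critical positions}.

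\smallskip
\textit{Step 2: the dynamics preserves the bands.} Let $\Sigma'$ be the finite set of $x\in C$ such that $x$ or $hx$ lies in $\Sigma$, or $hx$ or $h\iota x$ is a critical position. We claim that for $x\notin\Sigma'$:
\begin{enumerate}
\item[(i)] $h\iota x=\iota hx$;
\item[(ii)] if $x_n\to x$ and $y_n\to\iota x$, then for large $n$ the band arc from $x_n$ to $y_n$ is homotopic to a $G_n$-lift of the band arc from $h_nx_n$ to $h_ny_n$.
\end{enumerate}

By \eqref{eq:TV}, the set where $|\omega-1|>\Lambda_n^{-1/2}$ has $\mu$-measure $O(\Lambda_n^{1/2})$. So we can choose opposite points $x_n\to x$ and $y_n\to\iota x$ at both of which $\omega$ tends to $1$. Applying \eqref{eq:H} at both points and using \eqref{eq:opp}, we get
\begin{align*}
\Pi_{h_ny_n}(\zeta)&=g\circ\Pi_{y_n}(\zeta+o(1))
=g\circ\Pi_{x_n}(i\pi-\zeta+o(1))\\
&=\Pi_{h_nx_n}(i\pi-\zeta+o(1)).
\end{align*}
Thus the boundary geodesics over $h_nx_n$ and $h_ny_n$ run along each other in opposite directions. So $h_ny_n$ is within $o(1)$ of the point opposite to $h_nx_n$, which proves (i).

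The vertical segments from $h_nx_n$ and $h_ny_n$ to the core, joined by a short segment, form a band arc. By \eqref{eq:H}, it has a lift consisting of the paths $\Pi_{x_n}(H_n([0,i\pi/2]))$, the corresponding path for $y_n$, and a short segment. Prolonged across the cylinders, this lift is homotopic to the band arc from $x_n$ to $y_n$. This proves (ii) for our choice of points.

Any other choice differs by sliding the endpoints along short boundary arcs whose images contain no critical value. Such a sliding lifts, so (ii) holds in general.

\smallskip
\textit{Step 3: resonance and ladders.} By (i), the finite set of points to which $\iota$ does not extend continuously is invariant under $h$. Since $h$ has no periodic points, this set is empty. So $\iota$ extends to an orientation-reversing isometric involution of $C$ that commutes with $h$.

If $\iota(C_p)=C_q$, then $p$ and $q$ have the same period and opposite rotation numbers. These numbers are irrational, so the two cycles are different. Hence $F$ is resonant. We call $V_p$ and $V_q$ \textit{partners}.

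Choose $x\in C$ whose backward orbit avoids $\Sigma'$, and let $x_n\to x$ and $y_n\to\iota x$. The points $h^{-i}x$ and $h^{-i}\iota x$, $i\ge0$, are all distinct. Given $N$, for large $n$ the band arcs from $h_n^{-i}x_n$ to $h_n^{-i}y_n$, $0\le i\le N$, can be drawn disjointly. By (ii), they form a ladder for $G_n$. Since $G_n$ is equivalent to $F$, the map $F$ has a ladder of length $N$.

\smallskip
\textit{Step 4: degree two.} Suppose that $d=2$. The two resonant cycles contain both critical points. So $Q=\emptyset$ and every disk has a partner. We first show that $\iota$ interchanges the two critical positions.

For $x\in C$, band arcs slightly to the left and to the right of $x$ cut out a quadrilateral $R_n(x)$ between two partners. Call $x$ a \textit{gap} if $R_n(x)$ contains one of the disks $V_p$. Along a subsequence this does not depend on $n$. Gaps belong to $\Sigma$, and $x$ is a gap if and only if $\iota x$ is.

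Suppose that $hx$ is not a gap. Then $R_n(hx)$ has no critical value in its interior, so it lifts homeomorphically. Take the lift $R'$ whose left side is given by (ii). Its top and bottom sides follow the boundary circles, except that at a critical point they turn onto the bubble.

If exactly one of $hx$ and $\iota hx$ is a critical position, then the right side of $R'$ joins a rotation disk to a bubble. This contradicts (ii). If neither is, then $\partial R'$ is homotopic to $\partial R_n(x)$. As $R'$ contains no disk $V_p$, the point $x$ is then not a gap.

So if $\iota$ did not interchange the critical positions, both would be gaps, and the image of every gap would be a gap. The gaps would form a non-empty finite forward invariant set, which is impossible. Hence the two critical values lie on a single pair of partners.

Fix a large $n$ and one arc in each band. Call a non-peripheral curve \textit{free} if it can be isotoped off each of these arcs. Since $m\ge3$, there are at least two pairs of partners. So the union of the disks and the arcs is disconnected, and a curve separating two of its components is free.

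A free curve $\gamma$ does not separate partners. It therefore bounds a disk $\Omega$ that contains no critical value and contains a pair of partners. Let $\Omega'$ be a component of $G_n^{-1}(\Omega)$ containing one of the $V_p$. By (ii), each of our arcs is isotopic to a lift of a band arc, so $\partial\Omega'$ can be isotoped off each of them. Thus $\Omega'$ contains a pair of partners, and it misses the two disks with critical points. So $\partial\Omega'$ is free, and it maps onto $\gamma$ with degree one.

We obtain an infinite sequence of non-peripheral curves, each a degree one lift of the previous one. Transfer it to the rational map $f_0$ equivalent to $F_b$. Since $f_0^{-1}(P)$ strictly contains $P$, the lengths of the corresponding geodesics in $\EC\setminus P$ strictly decrease. This contradicts the discreteness of the length spectrum. Hence $d\ge3$.
\end{proof}

\subsection{Proof of the Main Lemma}

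\begin{proof}[Proof of the Main Lemma]
Under any of the three assumptions, Proposition \ref{prop:long} gives a constant $L^*$ such that $\max_pL_p(X)\le L^*$ for all solutions and all $M\ge0$. Choose $M_0$ so large that Proposition \ref{prop:small} applies.

By Proposition \ref{prop:compact} and continuity, the zero set of $(\xi,M)\mapsto\Xi_M(\xi)$ in $\MN\times[0,M_0]$ is compact. The homotopy invariance of the Brouwer degree gives
\[
\deg(\Xi_0,0)=\deg(\Xi_{M_0},0)=\pm1 .
\]
So there is a solution with $M=0$, and it is a conformal premodel.
\end{proof}

\end{document}
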